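\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{Int}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{The $C^*$-algebra of a topological foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A small transversal disc in a transversely oriented foliation defines a class in the $K$-theory of its $C^*$-algebra. By a theorem of Connes this class has infinite order when the foliation is smooth. We construct a topological foliation of a closed five-manifold by smooth surfaces, with Hausdorff holonomy groupoid, for which the class is zero in the reduced $C^*$-algebra and has infinite order in the full one. The Baum-Connes map of this foliation is therefore not injective, not even rationally.
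\end{abstract}

\section{Introduction}

The Baum-Connes conjecture for a foliation predicts that the $K$-theory of its reduced $C^*$-algebra is determined by the topology of the holonomy groupoid, \cite{C1}, \cite{BC}. Tu proved it for amenable foliations, \cite{Tu2}, and Higson, Lafforgue and Skandalis showed that it is false in general, \cite{HLS}. Their foliations have non-Hausdorff holonomy groupoids, while their Hausdorff examples do not come from foliated manifolds. As far as we know it has remained open whether the conjecture can fail for a foliated manifold whose holonomy groupoid is Hausdorff. We show that it can, on a closed manifold and for a foliation of class $C^{\infty,0}$, which means that the leaves are smooth and the holonomy continuous. The case of smooth holonomy is not decided here.

The starting point is Thomsen's calculation for the exponential function, \cite{Th}. The $K$-theory of the plane is carried by any small disc, a local homeomorphism acts on it by the sign of its orientation, and a Pimsner-Voiculescu sequence then shows that the class of the disc survives in the groupoid algebra. For smooth transversely oriented foliations Connes proved that this class always has infinite order, and for groups acting on the circle he needed no differentiability, \cite{C2}. We use Thomsen's argument to keep the class alive in the full $C^*$-algebra, and expanders to kill it in the reduced one. In particular, Connes' theorem fails for topological foliations in every codimension at least three. The use of a spectral gap comes from \cite{HLS}, and the comparison of graphs of large girth with a free group from \cite{WY} and \cite{FW}. What we add is a way to let an expander grow continuously inside a manifold without losing the Hausdorff property.

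\section{The $C^*$-algebras of a family of local homeomorphisms}

\subsection{The definition}
Let $N$ be a second countable locally compact Hausdorff space and $S$ a finite set. For $s\in S$, let $\varphi_s$ be a homeomorphism of an open set $D_s\subseteq N$ onto an open subset of $N$. For a reduced word $\gamma$ in the free group $\mathbb F_S$, let $\varphi_\gamma$ be the corresponding composition and $D_\gamma$ its natural domain. Then
$$
\Gamma_\varphi=\{(\gamma,z)\in\mathbb F_S\times N:\ z\in D_\gamma\}
$$
is a Hausdorff \'etale groupoid with the product $(\gamma',\varphi_\gamma(z))(\gamma,z)=(\gamma'\gamma,z)$. The \emph{groupoid of germs} $G_\varphi$ is obtained by identifying $(\gamma,z)$ and $(\gamma',z)$ when $\varphi_\gamma=\varphi_{\gamma'}$ near $z$. It is Hausdorff if and only if its unit space is closed, that is, if and only if the interior of the fixed point set of $\varphi_\gamma$ is closed in $D_\gamma$ for all $\gamma$.

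The full and the reduced $C^*$-algebra of a Hausdorff \'etale groupoid $H$ are denoted by $C^*(H)$ and $C^*_r(H)$, cf. \cite{Re}. The norm of the latter is the supremum over the regular representations $\pi_z$, $z\in H^0$. We use the following standard facts. An open invariant set $U\subseteq H^0$ gives an exact sequence
\begin{equation}\label{ext}
0\to C^*(H|_U)\to C^*(H)\to C^*(H|_{H^0\setminus U})\to 0 .
\end{equation}
A continuous homomorphism $H\to H'$ which is an open embedding on the unit space induces a $*$-homomorphism $C^*(H)\to C^*(H')$ by summation over the fibres. When $H$ is an open subgroupoid of $H'$ we also have $C^*_r(H)\subseteq C^*_r(H')$.

\subsection{The disc class}
Assume that $N$ is an oriented topological manifold of dimension $q$. An open set $B\subseteq N$ homeomorphic to $\mathbb R^q$ will be called a \emph{ball}. The orientation selects a generator $\beta_B$ of $K_q(C_0(B))\simeq\mathbb Z$. We use the same symbol for its image in the $K$-theory of $C_0(N)$, $C^*(H)$ or $C^*_r(H)$ when $H^0=N$, and call it a \emph{disc class}. Nested balls define the same class. Hence the class is independent of $B$ when $N$ is connected, and it is then denoted by $\beta$.

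\section{The Pimsner-Voiculescu sequence and the disc class}

The role of the six-term sequence in \cite{Th} is played here by the following extension of \cite{PV}. It applies because $C^*(\Gamma_\varphi)$ is the full crossed product by the partial action of $\mathbb F_S$ which the $\varphi_s$ generate.

\begin{thm}\label{PV} (McClanahan, \cite{Mc}) For $i\in\mathbb Z/2$ there is an exact sequence
$$
\bigoplus_{s}K_i(C_0(D_s))\to K_i(C_0(N))\to K_i(C^*(\Gamma_\varphi))\to\bigoplus_{s}K_{i-1}(C_0(D_s)).
$$
On the summand of $s$ the first map is the difference of the maps induced by the inclusion $D_s\subseteq N$ and by $\varphi_s:D_s\to N$. The second map is induced by inclusion.
\end{thm}

\begin{cor}\label{disc} Assume that $N$ is an oriented $q$-manifold and that all $\varphi_s$ preserve the orientation.
\begin{enumerate}
\item[i)] If $\sum_j m_j\beta_{B_j}=0$ in $K_q(C^*(\Gamma_\varphi))$, then $\sum_j m_j=0$.
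\item[ii)] If $N$ and all $D_s$ are disjoint unions of balls, then $K_q(C^*(\Gamma_\varphi))$ is generated by disc classes.
\end{enumerate}
\end{cor}
\begin{proof} The component of the Chern character in $H^q_c(N;\mathbb Q)$, evaluated on the orientation, is a homomorphism $K_q(C_0(N))\to\mathbb Q$ with the same non-zero value on all disc classes. It is natural for orientation preserving open embeddings, so it annihilates the range of the first map in Theorem \ref{PV}. This gives i). In case ii) the groups $K_{q-1}(C_0(D_s))$ vanish, and $K_q(C_0(N))$ is generated by disc classes.
\end{proof}

\section{Homeomorphisms of the three-torus from expanders without short cycles}

We are going to build a family of finite orbits depending on three parameters $(\theta,t,r)$. Each orbit is essentially an expander. It grows, one vertex at a time, as $r$ increases, and its vertices are exchanged from one colour to another as $t$ increases. A vertex cannot simply be dropped, because a cycle through it would then have trivial holonomy on only one side, and the groupoid would not be Hausdorff. The vertex is therefore first pushed in the $\theta$-direction out of the domain of the generators.

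In the rest of the note $\epsilon=10^{-3}$ and $n=10^9$, so that $26/\sqrt n\le\epsilon$. A \emph{cycle} in a graph is a closed path of positive length with no repeated vertex or edge.

\subsection{The graph}

\begin{lemma}\label{graph} There are a graph $X$ without loops and multiple edges, whose vertex set is a disjoint union of \emph{levels} $X_k=X_k^+\sqcup X_k^-$, $k\ge k_0$, and integers $10\le R_{k_0-1}\le R_{k_0}\le\cdots$ tending to infinity, such that the following hold when we set $w(x)=2^{-k}$ for $x\in X_k$.
\begin{enumerate}
\item[i)] All degrees are at most $7n$, and the levels of adjacent vertices differ by at most one.
\item[ii)] $4^k/3\le\# X_k^{\pm}\le 4^k/2$.
\item[iii)] The adjacency matrix of the subgraph spanned by $X_k\cup X_{k+1}$ differs from the matrix $\left(2n\,w(x)w(x')\right)$ by at most $12\sqrt n$ in norm.
\item[iv)] There are only finitely many cycles of each length.
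\item[v)] For $x\in X_k$ the vertices at distance at most $3R_{k+1}+1$ from $x$ span no cycle, and the sum of $w^2$ over them is at most $\epsilon^2/2$.
\end{enumerate}
\end{lemma}
\begin{proof} Consider the sum of $n$ independent uniformly distributed permutation matrices, restricted to the orthogonal complement of the constants. By \cite{BoC} its norm converges in probability, as the size grows, to the norm of the sum of the generators in $C^*_r(\mathbb F_n)$, which is $2\sqrt{n-1}$ by \cite{AO}. Call an $n$-tuple of permutations \emph{good} if the norm is at most $3\sqrt n$. On a large set at least half of the tuples are good.

For large $k$ take a set $\tilde X_k$ with $4^k$ elements and a four-to-one map $Q:\tilde X_{k+1}\to\tilde X_k$. Choose good tuples $(\sigma_{k,i})_i$ and $(\tau_{k,i})_i$ of permutations of $\tilde X_k$, uniformly and independently. Join $x\in\tilde X_k$ to $\sigma_{k,i}(x)$ and to $Q(\tau_{k,i}(x))$ for each $i$. Then i) holds. The matrix of $Q$ has norm $2$, so each of the four blocks of the adjacency matrix on $\tilde X_k\cup\tilde X_{k+1}$ is within $6\sqrt n$ of the corresponding block of $(2n\,w(x)w(x'))$. Thus iii) holds. Both properties pass to induced subgraphs.

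Let $N_{k,l}$ be the number of cycles of length $l$ whose lowest level is $k$. There are $O(4^{kl})$ ways to prescribe the vertices of such a cycle together with the permutation and the direction responsible for each edge. A prescription restricts $l$ different values of the permutations to at most four possibilities each. It is therefore realised with probability at most $2^l(4/(4^k-l))^l$, the factor $2^l$ accounting for the restriction to good tuples. The expectation of $N_{k,l}$ is thus bounded in $k$, and almost surely $\sum_k2^{-k}N_{k,l}<\infty$ for all $l$. Fix such an outcome, and choose $l_k\to\infty$ such that $\sum_{l\le l_k}N_{k,l}\le 2^k$ for large $k$. Delete a vertex of level $k$ from each cycle counted in this sum, discard finitely many levels, and divide each remaining level as evenly as possible. The resulting graph has no loops or multiple edges and satisfies i)--iv).

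If $R_{k+1}$ is replaced by a constant, then v) holds for all large $k$ by i) and iv). It remains to let $R_k$ grow sufficiently slowly and to increase $k_0$.
\end{proof}

The \emph{type} of an edge consists of the parity of its lowest level and of the information whether its endpoints both have sign $+$, both have sign $-$, or have different signs. The edges of each of the six types can be divided into $14n$ matchings. Orient the edges arbitrarily and label each by its matching. The set $S$ of labels has $84n$ elements, and each label has a type. Set $\kappa(s)=1,-1,0$, respectively, in the three cases for the signs. An edge from $x$ to $x'$ labelled $s$ is said to \emph{leave $x$ with the letter} $s$, and to leave $x'$ with the letter $s^{-1}$. We write $cx$ for the neighbour reached from $x$ with the letter $c$, if there is one.

Next we attach a finite tree to each vertex. Let $Y$ be the graph with the vertices $(\gamma,x)$, where $x\in X_k$ and $\gamma\in\mathbb F_S$ has length $|\gamma|\le R_k$. Such a vertex is given the level $k$, and $(1,x)$ is identified with $x$. The edges of $Y$ are those of $X$ and the \emph{tree edges}, which go from $(\gamma,x)$ to $(s\gamma,x)$ and have the label $s$. All cycles of $Y$ lie in $X$. We note that
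\begin{equation}\label{forest}
\text{a forest with degrees at most } 2\#S \text{ has adjacency norm at most } 26\sqrt n ,
\end{equation}
since it embeds in the $168n$-regular tree.

\subsection{The tiles}
Choose pairwise disjoint intervals $[\delta_x-2\eta_x,\delta_x+2\eta_x]\subseteq(0,\frac1{10})$, $x\in X$, with $\eta_x>0$. For $x\in X_k^{\pm}$ and $y=(t,r)\in\mathbb R^2$, set $m_x=(\pm\frac12,k)$, $\nu_x(y)=\|y-m_x-(\delta_x,\delta_x)\|_\infty$ and
$$
K_x=\{\nu_x\le\tfrac34\},\qquad K_x'=\{\nu_x\le\tfrac34+\eta_x\}.
$$
Let $\psi_x:\mathbb R^2\to[0,1]$ be continuous, equal to $1$ on $K'_x\setminus\Int K_x$ and equal to $0$ where $|\nu_x-\frac34|\ge2\eta_x$. If $\psi_x(y)>0$, one of the coordinates of $y$ is within $2\eta_x$ of $\delta_x+\frac14\mathbb Z$. For given $y$ this happens for at most two $x$. Moreover,
\begin{equation}\label{alive}
\begin{split}
&\|y-m_x\|_\infty\le\tfrac12\ \Rightarrow\ y\in K_x,\\
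&y\in K_x \text{ or } \psi_x(y)>0\ \Rightarrow\ \|y-m_x\|_\infty<1 .
\end{split}
\end{equation}
For a vertex $v=(\gamma,x)$ where $\gamma\ne1$ has the rightmost letter $c$, set $K_v=K_x\setminus\Int K'_{cx}$ if $cx$ exists, and $K_v=K_x$ otherwise. For an edge $e$ between $v$ and $v'$, set $K_e=K_v\cap K_{v'}$. Finally, with $k(x)$ denoting the level of $x$, define continuous functions $f_v:\mathbb R^2\to[0,20]$ by
\begin{align*}
f_x(y)&=10\max_{x'\in X}\ \psi_{x'}(y)\min\left\{1,\frac{\left(R_{k(x')}+1-\dist(x,x')\right)_+}{R_{k(x')}}\right\},\\
f_{(\gamma,x)}(y)&=f_x(y)+\frac{10|\gamma|}{R_{k(x)}} .
\end{align*}

\begin{lemma}\label{tiles} Let $v$ be a vertex of $Y$ of level $k$, and let $y\in\mathbb R^2$.
\begin{enumerate}
\item[i)] The non-empty sets among the $K_v$ and $K_e$ are closed polygonal discs. If two different edges $e,e'$ leave $v$ with the same letter, then $K_e\cap K_{e'}=\emptyset$.
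\item[ii)] If $e$ joins $v$ and $v'$, then $|f_v-f_{v'}|\le10/R_{k-1}\le1$ on $K_e$.
\item[iii)] If $y\in K_v$ and $f_v(y)<10$, then for every letter $c\in S\cup S^{-1}$ there is an edge $e$ which leaves $v$ with the letter $c$ and has $y\in\Int K_e$.
\item[iv)] Every cycle of $Y$ has a vertex $x$ with $f_x(y)=0$. The sum of $w(x)^2$ over the $x\in X$ with $f_x(y)>0$ is at most $\epsilon^2$.
\end{enumerate}
\end{lemma}
\begin{proof} i) Squares belonging to different vertices of $X$ have their sides on different lines, and $K'_{cx}$ is larger than $K_x$. Hence each non-empty set in question is a non-degenerate rectangle or L-shaped. Two edges leave $v$ with the same letter $c$ only when $v=x\in X$ and they go to $cx$ and to $(c,x)$. The sets $K_{cx}$ and $K_{(c,x)}$ are disjoint.

ii) This is clear for tree edges. For an edge of $X$, note that by (\ref{alive}) only vertices $x'$ of level at least $k-1$ contribute to the maxima when $y\in K_v$.

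iii) Write $v=(\gamma,x)$. Then $|\gamma|<R_k$ and $f_x(y)<10$. The last inequality shows that $y\notin K'_{x'}\setminus\Int K_{x'}$ when $x'$ is $x$ or a neighbour of $x$. Thus $y\in\Int K_x$, and for each neighbour $x'$ either $y\in\Int K_{x'}$ or $y\notin K'_{x'}$. If $v=x$, we take the edge to $cx$ when $cx$ exists and $y\in\Int K_{cx}$, and the tree edge otherwise. If $v\ne x$, then $y\in\Int K_v$ and all tree edges at $v$ have $K_e=K_v$.

iv) The $x\in X$ with $f_x(y)>0$ lie in the union of at most two metric balls, with centres $x',x''$ and radii $R_{k(x')},R_{k(x'')}$, where $|k(x')-k(x'')|\le1$. A cycle in this union either lies in one of them, or lies within distance $3R_{k(x')+1}+1$ of $x'$. Both assertions follow from v) of Lemma \ref{graph}.
\end{proof}

\subsection{The homeomorphisms}
Let $T=(\mathbb R/100\mathbb Z)\times\mathbb T^2$. We refer to the first coordinate of a point in $T$ as its \emph{height}. Identify a neighbourhood of $0$ in $\mathbb T^2$ with a neighbourhood of $0$ in the plane. Let $O_k$ be the open disc with centre $(2^{-k},0)$ and radius $2^{-k}/10$. Choose closed discs $\Delta_k$, shrinking to $0$, such that $O_k\cup O_{k+1}\subseteq\Delta_k$ and $\Delta_k\cap\Delta_l=\emptyset$ when $|k-l|\ge2$. For the finitely many vertices $v$ of level $k$, choose maps $h_v$ of the form $y\mapsto ay+b$, $a>0$, such that the sets $h_v(K_v)$ are disjoint subsets of $O_k$. Then
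$$
j_v:(\mathbb R/100\mathbb Z)\times K_v\to T,\qquad j_v(\theta,y)=(\theta+f_v(y),h_v(y)),
$$
are orientation preserving embeddings with disjoint ranges.

The second part of the next proof adapts the usual argument that generic homeomorphisms generate a free group, cf. \cite{Gh}.

\begin{lemma}\label{homeo} There is an action of $\mathbb F_S$ on $T$ by orientation preserving homeomorphisms with the following properties.
\begin{enumerate}
\item[i)] If $e$ is an edge from $v$ to $v'$ labelled $s$, then $s\circ j_v=j_{v'}$ on $(\mathbb R/100\mathbb Z)\times K_e$.
\item[ii)] There is a dense invariant set $T_0\subseteq T$ such that every cycle in the graph on $T_0$ with the edges $z\to sz$ has the form $j_{v_1}(p),\dots,j_{v_l}(p)$ for some $p$ and some cycle $v_1,\dots,v_l$ in $Y$.
\end{enumerate}
\end{lemma}
\begin{proof} Fix $s\in S$. Every edge labelled $s$ has both ends in the levels $k,k+1$ for a unique $k$ of the parity given by the type of $s$. For each such $k$, the maps $h_{v'}h_v^{-1}:h_v(K_e)\to h_{v'}(K_e)$ are finitely many orientation preserving homeomorphisms between polygonal discs in $\Int\Delta_k$. Their domains are disjoint and so are their ranges, by i) of Lemma \ref{tiles}. By the Schoenflies theorem they extend to a homeomorphism of $\Delta_k$ which fixes the boundary. These extensions and the identity elsewhere define a homeomorphism $\hat s$ of $\mathbb T^2$.

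Let $F_s$ be the closed set consisting of $0$ and the sets $h_v(K_e)$, where $e$ is labelled $s$ and starts at $v$. Define $d_s$ on $F_s$ by $d_s(0)=0$ and $d_s(h_v(y))=f_{v'}(y)-f_v(y)$. This function is continuous by ii) of Lemma \ref{tiles}, and we extend it continuously to $\mathbb T^2$. The homeomorphism $(\theta,u)\mapsto(\theta+d_s(u),\hat s(u))$ satisfies i).

Let $\mathcal S$ be the set of $S$-tuples of orientation preserving homeomorphisms of $T$ whose $s$-th entry agrees with the one just defined on $E_s=(\mathbb R/100\mathbb Z)\times F_s$. It is a non-empty closed subset of a Polish group, and all its elements satisfy i). For a reduced word $\gamma=c_l\cdots c_1$ with $c_1=s\in S$, set
$$
C_\gamma=\{z\in T\setminus E_s:\ \gamma z=z,\text{ and } z,\ c_1z,\ \dots,\ c_{l-1}\cdots c_1z\text{ are distinct}\}.
$$
Let $B\subseteq T\setminus E_s$ be compact with non-empty interior. The tuples for which $B\subseteq C_\gamma$ form a locally closed subset of $\mathcal S$, and we claim that it has empty interior. Take such a tuple and a point $z\in\Int B$. Replace $s$ by $s\circ g$, where $g$ moves $z$ and is supported in a small ball around $z$ inside $B$. After its first step, the new path of $z$ along $\gamma$ follows the old path of $g(z)$. Indeed, the intermediate points of that path are outside the support of $g$, and $c_l\ne s^{-1}$ because the points are distinct and $\gamma$ is reduced. The new path therefore ends at $g(z)\ne z$, proving the claim.

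By Baire's theorem there is a tuple for which every $C_\gamma$ has empty interior, and hence is nowhere dense, being locally closed. Let $T_0$ be the complement of the union of all translates of the sets $C_\gamma$ and of the fixed circle $(\mathbb R/100\mathbb Z)\times\{0\}$. A cycle in $T_0$ can only use edges $z\to sz$ with $z\in E_s$, and ii) follows from i).
\end{proof}

Fix such an action. Let $M\subseteq T$ be the set of points with height in $(-3,3)$, and set
$$
\varphi_s=s|_M,\qquad \Gamma=\Gamma_\varphi,\qquad G=G_\varphi .
$$
Set also $P=(-5,5)\times\mathbb R^2$ and
$$
U=\{j_v(\theta,y):\ (\theta,y)\in P,\ y\in K_v,\ \theta+f_v(y)<5\},
$$
and define $\Pi:U\to P$ by $\Pi(j_v(p))=p$.

\begin{lemma}\label{haus} $U$ is open and $G$-invariant, and $\Pi$ is constant on orbits and has finite fibres. The groupoid $G$ is Hausdorff, its isotropy over $U$ is trivial, and the quotient map $\Gamma\to G$ is bijective over $T\setminus U$.
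\end{lemma}
\begin{proof} When $z=j_v(\theta,y)\in U$ we have $f_v(y)<10$, so iii) of Lemma \ref{tiles} applies. It shows that $U$ is open, and that for each letter $c$ there is a neighbour $v'$ of $v$ such that $c\circ j_v=j_{v'}$ near $(\theta,y)$. If $z\in D_c$, one of the points $z,cz$ is in $M$, and by ii) of Lemma \ref{tiles} both have height in $(-4,4)$. Thus $cz\in U$ and $\Pi(cz)=\Pi(z)$. The fibres of $\Pi$ are finite by (\ref{alive}).

We shall use the following observation.
\begin{enumerate}
\item[$(*)$] If $v_1,\dots,v_l$ is a cycle in $Y$ and $j_{v_1}(p),\dots,j_{v_l}(p)$ is a closed path along the maps $\varphi_s^{\pm1}$, then this path lies in $U$.
\end{enumerate}
Indeed, write $p=(\theta,y)$. All points of the path have height in $(-4,4)$, and by iv) of Lemma \ref{tiles} one of them has height $\theta$.

For $\gamma\ne1$, let $N_\gamma$ be the set of fixed points of $\varphi_\gamma$ in $U$. By the first paragraph the path of a point in $N_\gamma$ follows a closed path in $Y$, and nearby points follow the same one. Hence $N_\gamma$ is open. This path in $Y$ has no backtracking, so it contains a cycle of length at most $|\gamma|$. By iv) of Lemma \ref{graph} only finitely many paths can occur. If $z\in D_\gamma$ is a limit of points from $N_\gamma$, we may therefore assume that they all follow the same path. Since the sets $K_e$ are closed, $z$ follows it too. Then $\gamma z=z$, and $z\in U$ by $(*)$ and the invariance of $U$. Thus $N_\gamma$ is closed in $D_\gamma$.

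Finally, let $\varphi_\gamma$ be the identity on an open set $O$. The path of a point in $O\cap T_0$ contains a cycle, so the point is in $U$ by ii) of Lemma \ref{homeo} and $(*)$. Since $T_0$ is dense it follows that $O\subseteq N_\gamma$. Hence $N_\gamma$ is the interior of the fixed point set of $\varphi_\gamma$, and the remaining assertions follow.
\end{proof}

\section{The disc class of $G$}

Let $\alpha:\mathbb R/100\mathbb Z\to[0,1]$ be continuous, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. We consider it also as a function of the height on $T$. Let $u_s\in C_c(G)$ be the function which takes the value $\alpha(z)\alpha(sz)$ on the germ of $\varphi_s$ at $z\in M$ and is zero elsewhere. Set
$$
a=\frac1{2n}\sum_{s\in S}(u_s+u_s^*),\qquad b=\frac1{2n}\sum_{s\in S}\kappa(s)(u_s+u_s^*),
$$
and let $\vartheta\in C(T)$ be a real function which equals the height on $M$.

For $p\in P$, let $\pi_p$ be the representation of $C^*_r(G)$ on $l^2(\Pi^{-1}(p))$ obtained by adding the regular representations of the orbits in $\Pi^{-1}(p)$. We identify this space with a subspace of $l^2(Y)$ via $j_v(p)\mapsto v$, and extend operators by zero. The $\pi_p$ and the $\pi_z$, $z\notin U$, form a faithful family. When $z\notin U$, Lemma \ref{haus} identifies the set of germs at $z$ with a subtree of the Cayley tree of $\mathbb F_S$. Therefore, by (\ref{forest}),
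\begin{equation}\label{tempered}
\|\pi_z(a)\|\le\epsilon,\qquad z\notin U .
\end{equation}
Let $\lambda(p)$ be the largest eigenvalue of $\pi_p(a)$ on $l^2(Y)$, and set
$$
W=\{p\in P:\ \lambda(p)>\tfrac1{10}\},\qquad B=(-1,1)\times(-\tfrac12,\tfrac12)\times(k_0,\infty).
$$

\begin{lemma}\label{spec} Write $p=(\theta,y)=(\theta,t,r)$.
\begin{enumerate}
\item[i)] $\lambda$ is continuous, and $\pi_p(a)$ has at most one eigenvalue outside $[-\epsilon,\epsilon]$, counted with multiplicity. On $W$ the non-negative unit eigenvector $\xi_p$ for $\lambda(p)$ depends continuously on $p$.
\item[ii)] $\lambda>\frac14$ on the closure of $B$.
\item[iii)] On $W$ we have $|\theta|<2$, $|t|<2$ and $r>k_0-1$. The continuous function $Z(p)=\left<\pi_p(\vartheta+ib)\xi_p,\xi_p\right>$ satisfies
$$
|\operatorname{Re}Z-\theta|<\tfrac1{100},\qquad \pm\operatorname{Im}Z>\tfrac1{20}\ \text{ when }\pm t\ge\tfrac12 .
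$$
\end{enumerate}
\end{lemma}
\begin{proof} Set $\alpha_v(p)=\alpha(\theta+f_v(y))$ when $y\in K_v$ and $\alpha_v(p)=0$ otherwise. By iii) of Lemma \ref{tiles}, $f_v\ge10$ on the boundary of $K_v$, so $\alpha_v$ is continuous on $P$. Locally only finitely many $\alpha_v$ are non-zero. The $(v,v')$-entry of $\pi_p(a)$ is $\alpha_v(p)\alpha_{v'}(p)/2n$ when $v,v'$ are adjacent in $Y$, and it is zero otherwise. Thus $\pi_p(a)$, and likewise $\pi_p(b)$ and $\pi_p(\vartheta)\xi_p$ once i) is known, depend continuously on $p$.

Define $\zeta_p\in l^2(Y)$ by $\zeta_p(x)=\alpha_x(p)w(x)$ on $X$ and by zero elsewhere. By (\ref{alive}) the $x$ with $\alpha_x(p)\ne0$ lie in two consecutive levels, so $\|\zeta_p\|^2\le2$. Applying iii) of Lemma \ref{graph} to the edges of $X$ and (\ref{forest}) to the tree edges, we find that
\begin{equation}\label{rankone}
\left\|\pi_p(a)-\zeta_p\zeta_p^*\right\|\le\frac{12\sqrt n+26\sqrt n}{2n}\le\epsilon .
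\end{equation}
Together with the Perron-Frobenius theorem this gives i), and it shows that $\lambda(p)\ge\|\zeta_p\|^2-\epsilon$.

When $p\in\overline B$ there are a level $k$ and a sign such that $y\in K_x$ for all $x\in X_k^{\pm}$, by (\ref{alive}). For such $x$ we have $\alpha_x(p)=1$ unless $f_x(y)>0$. Hence $\|\zeta_p\|^2\ge\frac13-\epsilon^2$ by iv) of Lemma \ref{tiles}, and ii) follows.

Let $p\in W$. Then $\zeta_p\ne0$, which by (\ref{alive}) gives the bounds on $t$ and $r$. Let $E$ be the projection onto the vertices with $f_v(y)>0$. Then $\|E\zeta_p\|\le\epsilon$, and (\ref{rankone}) implies that
$$
\|E\xi_p\|\le\lambda(p)^{-1}\left(\sqrt2\,\|E\zeta_p\|+\epsilon\right)\le25\epsilon .
$$
In particular $\xi_p(v)\ne0$ for some $v$ with $f_v(y)=0$, so that $\alpha(\theta)\ne0$ and $|\theta|<2$. On the support of $\xi_p$ we have $\theta+f_v(y)<2$ and hence $f_v(y)<4$. Therefore
$$
0\le\operatorname{Re}Z(p)-\theta=\sum_v\xi_p(v)^2f_v(y)\le4(25\epsilon)^2<\tfrac1{100}.
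$$
If $\pm t\ge\frac12$, all $x\in X$ with $y\in K_x$ have the sign $\pm$. Then $\pi_p(a\mp b)$ is supported on tree edges, with entries in $[0,1/n]$, and its norm is at most $\epsilon$ by (\ref{forest}). It follows that $\pm\operatorname{Im}Z(p)\ge\lambda(p)-\epsilon>\frac1{20}$.
\end{proof}

We can now prove the result on which the note rests. Recall that $G$ is a Hausdorff groupoid of germs, generated by finitely many orientation preserving homeomorphisms between open subsets of the three-torus.

\begin{thm}\label{main} The disc class $\beta$ has infinite order in $K_1(C^*(G))$, and it is zero in $K_1(C^*_r(G))$.
\end{thm}
\begin{proof} We begin with the full algebra. Set
$$
N^+=\bigcup_v j_v\left((-50,50)\times\Int K_v\right).
$$
Let $\Gamma^+$ be the groupoid of words for the family obtained by restricting each $s$ to the union of the sets $j_v((-50,50)\times\Int K_e)$, where $e$ is labelled $s$ and starts at $v$. By i) of Lemma \ref{tiles}, $N^+$ and these domains are disjoint unions of balls. By iii) of the same lemma we have open inclusions
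$$
\Gamma|_U\subseteq\Gamma^+\subseteq\mathbb F_S\ltimes T,\qquad \Gamma|_U\subseteq\Gamma\subseteq\mathbb F_S\ltimes T .
$$
Sending an arrow from $j_v(p)$ to $j_{v'}(p)$ to $(p,v',v)$ maps $\Gamma^+$ into the product of the space $\mathbb R^3$ with the full equivalence relation on $Y$. This gives a $*$-homomorphism
$$
\omega:C^*(\Gamma^+)\to C_0(\mathbb R^3)\otimes\mathbb K(l^2(Y))
$$
which sends every disc class to the same generator of $K_1\simeq\mathbb Z$. On $C^*(\Gamma|_U)$ it factors through $C^*(G|_U)$.

Assume that $m\beta=0$ in $K_1(C^*(G))$, and let $B_0\subseteq U$ be a ball. Then $m\beta_{B_0}\in K_1(C^*(G|_U))$ is in the range of the boundary map of (\ref{ext}). By Lemma \ref{haus} the extensions (\ref{ext}) for $\Gamma$ and $G$ have the same quotient. There is therefore an element $x\in K_1(C^*(\Gamma|_U))$ which maps to $m\beta_{B_0}$ in $K_1(C^*(G|_U))$ and to zero in $K_1(C^*(\Gamma))$. By ii) of Corollary \ref{disc} the image of $x$ in $K_1(C^*(\Gamma^+))$ has the form $\sum_jm_j\beta_{B_j}$. Applying $\omega$ we see that $\sum_jm_j=m$. On the other hand, the sum vanishes in $K_1(C^*(\mathbb F_S\ltimes T))$, so $\sum_jm_j=0$ by i) of Corollary \ref{disc}. Hence $m=0$.

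We turn to the reduced algebra. Let $\mathcal D$ be the set of bounded continuous functions $g$ on $W$ for which there is an element $\iota(g)\in C^*_r(G)$ such that
$$
\pi_p(\iota(g))=g(p)\,\xi_p\xi_p^*,\qquad p\in W,
$$
while $\iota(g)$ is annihilated by $\pi_p$ for $p\notin W$ and by $\pi_z$ for $z\notin U$. Then $\mathcal D$ is a $C^*$-algebra and $\iota$ an isometric $*$-homomorphism. Let $\chi:\mathbb R\to\mathbb R$ be continuous and zero on $(-\infty,\frac1{10}]$. By (\ref{tempered}) and Lemma \ref{spec}, the elements $\chi(a)$ and $\chi(a)(\vartheta+ib)\chi(a)$ show that
\begin{equation}\label{inD}
\chi(\lambda)\in\mathcal D,\qquad \chi(\lambda)^2Z\in\mathcal D .
\end{equation}
Furthermore $C_0(W)\subseteq\mathcal D$. To see this, let $g\in C_c(W)$, and let $\alpha'$ be a continuous function of the height which is $1$ on $[-2,2]$ and $0$ outside $(-3,3)$. Then $(g\circ\Pi)\alpha'$ has compact support in $U$, so it is an element of $C(T)$. Its product with $\chi(a)$ is $\iota(g)$ when $\chi=1$ on $\lambda(\supp g)$.

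Let $\mathbb D$ be the open disc in $\mathbb C$ with centre $0$ and radius $\frac1{20}$. For $F\in C_0(\mathbb D\times(k_0,\infty])$, extended by zero, define a function on $W$ by
$$
\Psi(F)(p)=F(Z(p),r).
$$
By iii) of Lemma \ref{spec}, $\Psi(F)$ vanishes outside $B$. We claim that $\Psi(F)\in\mathcal D$. It suffices to consider $F=g\otimes\rho$ where $\rho$ is constant near $\infty$. Choose $\chi_0,\chi_1$ as above such that $\chi_0=0$ on $(-\infty,\frac18]$, $\chi_0=1$ on $[\frac14,\infty)$ and $\chi_1=1$ on $[\frac18,\infty)$. By ii) of Lemma \ref{spec},
$$
\Psi(F)=\rho(\infty)\,\chi_0(\lambda)\,g\left(\chi_1(\lambda)^2Z\right)+\left(\rho(r)-\rho(\infty)\right)\chi_0(\lambda)\,g(Z).
$$
The first term is in $\mathcal D$ by (\ref{inD}) and the Stone-Weierstrass theorem. The second is in $C_c(W)$ by the bounds in iii) of Lemma \ref{spec}. This proves the claim.

The restriction $\Psi_0$ of $\Psi$ to $C_0(\mathbb D\times(k_0,\infty))$ takes values in $C_0(B)$. On the four sides of $\overline B$ where $|\theta|=1$ or $|t|=\frac12$, the segment from $Z(p)$ to $\theta+it$ misses $\mathbb D$. Hence $\Psi_0$ is homotopic to the map induced by the inclusion of the ball $\mathbb D\times(k_0,\infty)$ in the ball $B$, and it is an isomorphism on $K$-theory. Since $C_0(\mathbb D\times(k_0,\infty])$ is contractible, we conclude that
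\begin{equation}\label{zero}
\iota_*:K_1(C_0(B))\to K_1(C^*_r(G))\ \text{ is zero.}
\end{equation}

It remains to identify the range of (\ref{zero}). Choose a vertex $v$ and a ball $B_0\subseteq B$ such that $\xi_p(v)>0$ on $B_0$. Then $j_v(B_0)\subseteq U$. Let $\iota_0:C_0(B_0)\to C(T)$ be induced by $j_v$. For $g\in C_c(B_0)$, take $g'\in C_c(B_0)$ equal to $1$ on $\supp g$ and set $\iota_1(g)=\iota(g')\iota_0(g/\xi(v))$. Then $\pi_p(\iota_1(g))=g(p)\,\xi_p\delta_v^*$, where $\delta_v$ is the basis vector at $v$. It follows that
$$
\begin{pmatrix}g_{11}&g_{12}\\ g_{21}&g_{22}\end{pmatrix}\mapsto
\begin{pmatrix}\iota(g_{11})&\iota_1(g_{12})\\ \iota_1(\overline{g_{21}})^*&\iota_0(g_{22})\end{pmatrix}
$$
extends to a $*$-homomorphism $M_2(C_0(B_0))\to M_2(C^*_r(G))$. Therefore $\iota$ and $\iota_0$ agree on $K_1(C_0(B_0))$. Since $\iota_0$ takes a generator to $\beta$, (\ref{zero}) shows that $\beta=0$.
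\end{proof}

\section{The $C^*$-algebra of a foliation}

A foliation of a topological manifold is of class $C^{\infty,0}$ when it is given by charts whose transition maps are smooth along the leaves, with all leafwise derivatives continuous. Its holonomy groupoid is equivalent to the \'etale groupoid $H$ of holonomy germs on a complete transversal. We work with $H$, since the Hausdorff property, the $K$-theory of the $C^*$-algebras and the Baum-Connes map are invariant under equivalence, cf. \cite{MRW}, \cite{Tu1}. The Baum-Connes map is the composition
\begin{equation}\label{mu}
K_*^{\rm top}(H)\to K_*(C^*(H))\to K_*(C^*_r(H)),
\end{equation}
where $K_*^{\rm top}(H)$ is the limit of the groups $KK_*^H(C_0(\mathcal Y),C_0(H^0))$ over the cocompact parts $\mathcal Y$ of a universal proper $H$-space.

\begin{thm}\label{main2} For every $q\ge3$ there is a closed connected manifold of dimension $q+2$ with a transversely oriented $C^{\infty,0}$ foliation of codimension $q$ such that
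\begin{enumerate}
\item[i)] the holonomy groupoid is Hausdorff and all holonomy groups are free,
\item[ii)] the class of a small transversal disc is zero in the $K$-theory of the reduced $C^*$-algebra and has infinite order in that of the full $C^*$-algebra, and
\item[iii)] the kernel of the Baum-Connes map contains an element of infinite order.
\end{enumerate}
\end{thm}
\begin{proof} Let first $q=3$. To restrict the generators to $M$ we use a plug of Wilson's kind, \cite{Wi}. Set $J=(\mathbb R/100\mathbb Z)\setminus(-3,3)$. On $[-1,1]\times T$, with coordinates $(\tau,\theta,u)$, consider the vector field
$$
g(\tau,\theta)\frac{\partial}{\partial\tau}+h(\tau)\,\Xi ,
$$
where $\Xi$ is a constant vector field of irrational slope on $\mathbb T^2$. The smooth function $g\ge0$ is even in $\tau$, equals $1$ for $|\tau|\ge\frac34$, and has the zero set $\{\pm\frac12\}\times J$. The smooth function $h$ is odd, vanishes for $|\tau|\ge\frac34$, and has $h(\frac12)\ne0$. This field has no zeros and no periodic orbits. When $z\in M$ the orbit entering at $(-1,z)$ leaves at $(1,z)$, because $h/g$ is odd in $\tau$. When $z\notin M$ the orbits through $(\pm1,z)$ never cross the plug. The orbits which miss the boundary make up the compact set
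$$
L=[-\tfrac12,\tfrac12]\times J\times\mathbb T^2 .
$$

Let $\Sigma$ be a two-sphere with $2\#S$ open discs removed, and name its boundary circles $C_s^{\pm}$, $s\in S$. Foliate $\Sigma\times T$ by the surfaces $\Sigma\times\{z\}$. For each $s$ take a copy of $\mathbb T\times[-1,1]\times T$, foliated by the products of the circle $\mathbb T$ with the orbits. Glue $(c,-1,z)$ to $(c,z)\in C_s^-\times T$ and $(c,1,z)$ to $(c,sz)\in C_s^+\times T$. The result is a closed connected five-manifold with a transversely oriented $C^{\infty,0}$ foliation.

Consider $T$ as the transversal over an interior point of $\Sigma$. A leaf which meets $T$ consists of copies of $\Sigma$, of compact cylinders joining the copies at $z$ and $sz$ for $z\in M$, and of half-infinite cylinders. Hence the holonomy germs from $T$ to $T$ form the groupoid $G$. The other leaves lie in the $\#S$ copies of $\mathbb T\times L$. They are cylinders and have no holonomy. Add finitely many discs to $T$ to get a complete transversal, and let $H$ be its groupoid of holonomy germs. An element of $H$ which is a limit of units belongs to an isotropy group. Either this group is trivial, or a bisection conjugates the element into $G$. Since $G$ is Hausdorff, the element is a unit in both cases, and $H$ is Hausdorff. By Lemma \ref{haus} the non-trivial isotropy groups are subgroups of $\mathbb F_S$. This proves i).

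Since $G$ is an open subgroupoid of $H$, Theorem \ref{main} shows that $\beta=0$ in $K_1(C^*_r(H))$. For the full algebra, consider the extension (\ref{ext}),
$$
0\to I\to C^*(H)\to A\to0,
$$
given by the saturation of $T$. By \cite{MRW}, $C^*(G)$ is a full corner in $I$, so $\beta$ has infinite order in $K_1(I)$. Furthermore, $A$ is Morita equivalent to a direct sum of copies of $C(L)\rtimes\mathbb R$.

Complex conjugation of functions on $H$ induces involutions on the $K$-groups of $I$ and $A$. We claim that the involution on $K_0(A)$ is trivial. For $\theta_0\in J$ the inclusion of the invariant torus $\{\frac12\}\times\{\theta_0\}\times\mathbb T^2$ in $L$ is a homotopy equivalence. By Connes' Thom isomorphism, \cite{C3}, restriction to these tori is therefore an isomorphism on $K_0(A)$, and it commutes with conjugation. The algebra of each torus is stably isomorphic to an irrational rotation algebra. Its $K_0$-group is mapped injectively to $\mathbb R$ by the trace of the transverse Lebesgue measure, and this trace takes the same value on a projection and its conjugate. This proves the claim.

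The boundary map $K_0(A)\to K_1(I)$ is given by $x\mapsto e^{2\pi ix}$ on self-adjoint lifts, so it anticommutes with conjugation. Conjugation acts therefore as $-1$ on its range. But conjugation fixes $\beta$, because the generator of $K_1(C_0(\mathbb R^3))$ is given by a homeomorphism $S^3\to SU(2)$, and complex conjugation is an inner automorphism of $SU(2)$. No non-zero multiple of $\beta$ can then be in the range of the boundary map, and $\beta$ has infinite order in $K_1(C^*(H))$. This proves ii) for $q=3$.

For $q>3$, take the product with the torus $\mathbb T^{q-3}$, foliated by points. Then i) persists, and both algebras are tensored by $C(\mathbb T^{q-3})$. The new disc class is the product of $\beta$ with the disc class of the torus, which is part of a basis for its $K$-theory. Hence ii) persists too.

Finally, $T'=T\times\mathbb T^{q-3}$ is compact and open in the unit space of $H$. The arrows with source in $T'$ form a free, proper and cocompact $H$-space $\mathcal Y$ with $KK^H_*(C_0(\mathcal Y),C_0(H^0))\simeq K_*(C(T'))$, and on this group the first map in (\ref{mu}) is induced by the inclusion $C(T')\subseteq C^*(H)$. The disc class of $T'$ defines therefore an element of $K^{\rm top}_q(H)$. By ii) this element has infinite order and is annihilated by (\ref{mu}).
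\end{proof}

By the theorem of Connes, \cite{C2}, the foliations of Theorem \ref{main2} are not homeomorphic to smooth ones. A smooth counterexample with Hausdorff holonomy groupoid would have to involve a class other than that of a transversal disc.

\begin{thebibliography}{MRW}

\bibitem[AO]{AO} C. A. Akemann and P. A. Ostrand, \emph{Computing norms in group $C^*$-algebras}, Amer. J. Math. 98 (1976).

\bibitem[BC]{BC} P. Baum and A. Connes, \emph{Geometric $K$-theory for Lie groups and foliations}, Enseign. Math. 46 (2000).

\bibitem[BoC]{BoC} C. Bordenave and B. Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. 190 (2019).

\bibitem[C1]{C1} A. Connes, \emph{A survey of foliations and operator algebras}, Proc. Sympos. Pure Math. 38, Part 1, Amer. Math. Soc., 1982.

\bibitem[C2]{C2} A. Connes, \emph{Cyclic cohomology and the transverse fundamental class of a foliation}, in: Geometric methods in operator algebras, Pitman Res. Notes Math. 123, 1986.

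\bibitem[C3]{C3} A. Connes, \emph{An analogue of the Thom isomorphism for crossed products of a $C^*$-algebra by an action of $\mathbb R$}, Adv. Math. 39 (1981).

\bibitem[FW]{FW} M. Finn-Sell and N. Wright, \emph{Spaces of graphs, boundary groupoids and the coarse Baum-Connes conjecture}, Adv. Math. 259 (2014).

\bibitem[Gh]{Gh} \'E. Ghys, \emph{Groups acting on the circle}, Enseign. Math. 47 (2001).

\bibitem[HLS]{HLS} N. Higson, V. Lafforgue and G. Skandalis, \emph{Counterexamples to the Baum-Connes conjecture}, Geom. Funct. Anal. 12 (2002).

\bibitem[Mc]{Mc} K. McClanahan, \emph{$K$-theory for partial crossed products by discrete groups}, J. Funct. Anal. 130 (1995).

\bibitem[MRW]{MRW} P. Muhly, J. Renault and D. Williams, \emph{Equivalence and isomorphism for groupoid $C^*$-algebras}, J. Operator Theory 17 (1987).

\bibitem[PV]{PV} M. Pimsner and D. Voiculescu, \emph{$K$-groups of reduced crossed products by free groups}, J. Operator Theory 8 (1982).

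\bibitem[Re]{Re} J. Renault, \emph{A groupoid approach to $C^*$-algebras}, Lecture Notes in Math. 793, Springer, 1980.

\bibitem[Th]{Th} K. Thomsen, \emph{The $C^*$-algebra of the exponential function}, arXiv preprint, September 2011.

\bibitem[Tu1]{Tu1} J.-L. Tu, \emph{La conjecture de Novikov pour les feuilletages hyperboliques}, $K$-Theory 16 (1999).

\bibitem[Tu2]{Tu2} J.-L. Tu, \emph{La conjecture de Baum-Connes pour les feuilletages moyennables}, $K$-Theory 17 (1999).

\bibitem[WY]{WY} R. Willett and G. Yu, \emph{Higher index theory for certain expanders and Gromov monster groups, I}, Adv. Math. 229 (2012).

\bibitem[Wi]{Wi} F. W. Wilson, \emph{On the minimal sets of non-singular vector fields}, Ann. of Math. 84 (1966).

\end{thebibliography}

\end{document}
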